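\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}[section]
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[defn]{Remark}
\newtheorem{example}[defn]{Example}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tors}{\mathrm{tors}}

\begin{document}

\title[A uniform version of Masser's torsion bound]{On a uniform version of Masser's bound for the torsion of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. A theorem of Masser bounds $|A(L)_\tors|$ by a constant times $[L:K]^{g+\varepsilon}$, for all finite extensions $L/K$, and the known constants depend on the height of $A$. We remove this dependence while keeping the exponent $g$, which is optimal. Our constant is effective, and depends only on $g$, $[K:\Q]$, $\varepsilon$, and the residue characteristic of one place of potentially good reduction. In particular, the bound is uniform over all abelian varieties with integral moduli of a given dimension over number fields of a given degree.
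\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a number field, let $A/K$ be an abelian variety of dimension $g\geq 1$, and let $L/K$ be an extension of degree $D$. We are interested in how fast the finite group $A(L)_\tors$ can grow with $D$. Equivalently, we want to bound from below the degree of the field $K(T)$ generated by a finite subgroup $T\subseteq A(\overline K)$, in terms of $|T|$.

For a fixed $A$, Masser showed that $|A(L)_\tors|\ll_A (D\log 2D)^g$ (Theorem \ref{thm-masser}). His proof uses transcendence methods, and its explicit versions involve the Faltings height of $A$. On the other hand, the uniform boundedness conjecture predicts that the height should play no role, so one would like to know whether Masser's bound holds uniformly. The first test case is that of abelian varieties with potentially good reduction. Here uniform bounds do exist, by Clark and Xarles (Theorem \ref{thm-cx}), but they are exponential in $D$. For $g=1$, polynomial bounds were found by Hindry and Silverman \cite{hs} when $j$ is integral, and by Clark and Pollack \cite{cp} when $j$ is rational (see \cite{bourdon} for the exponent $1+\varepsilon$). For $g\geq 2$, the only uniform polynomial bounds that we know of are for abelian varieties with complex multiplication \cite{silverberg}, \cite{gr-cm}.

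In this article we prove that Masser's exponent holds uniformly, as soon as the residue characteristic of one place of potentially good reduction is bounded.

\begin{thm}\label{thm-main}
Let $g,d\geq 1$ and $\varepsilon>0$. There are effectively computable constants $c=c(g,d)$ and $C=C(g,d,\varepsilon)$ with the following property. Let $K$ be a number field of degree at most $d$, and let $A/K$ be an abelian variety of dimension $g$ with potentially good reduction at some place above the prime $\ell$. Then, for every finite extension $L/K$,
$$|A(L)_\tors|\leq C\cdot \ell^{\,c}\cdot [L:K]^{g+\varepsilon}.$$
\end{thm}

The exponent $g+\varepsilon$ cannot be replaced by $g$ (Example \ref{ex-sharp}). Every abelian variety has places of good reduction, and the least prime that does not divide an integer $N$ is $O(\log 3N)$. Hence we obtain the following consequences.

\begin{cor}\label{cor-main}
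There is an effectively computable $C'=C'(g,d,\varepsilon)$ such that, for every abelian variety $A$ of dimension $g$ over a number field $K$ of degree at most $d$, and every finite extension $L/K$:
\begin{enumerate}
\item If $A$ has potentially good reduction everywhere, then $|A(L)_\tors|\leq C'\,[L:K]^{g+\varepsilon}$.
\item In general, $|A(L)_\tors|\leq C'\,(\log 3N_A)^{c}\,[L:K]^{g+\varepsilon}$, where $N_A$ is the norm of the conductor of $A$.
\end{enumerate}
\end{cor}

For $p$-primary subgroups we recover the exact shape of Masser's bound, with a constant independent of $p$, and we also control the ramification at $p$.

\begin{thm}\label{thm-primary}
Let $K$, $A$, and $\ell$ be as in Theorem \ref{thm-main}. The constant $c=c(g,d)$ can be chosen so that, for every prime $p$:
\begin{enumerate}
\item If $[L:K]=D$, then $|A(L)[p^\infty]|\leq \ell^{\,c}\,(D\log 2D)^g$.
\item If $P\in A(\overline K)$ has order $p^n$, then $K(P)$ has a place above $p$ whose ramification index over $\Q$ is at least $\varphi(p^n)/\ell^{\,c}$.
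\end{enumerate}
\end{thm}

Part (2) is a version, in any dimension, of the bounds in terms of ramification that were studied for elliptic curves in \cite{lozano} and \cite{bd}.

The proofs use neither transcendence theory nor open image theorems. Their main ingredient is a local result. For a discretely valued field $F$ of mixed characteristic, we write $e_F$ for its absolute ramification index, and we put
$$\beta(e)=1+2ge(1+\log_2 e).$$

\begin{thm}\label{thm-local}
Let $F$ be a complete discretely valued field of characteristic $0$ that contains $\sqrt{-1}$, with algebraically closed residue field of characteristic $p$. Let $A/F$ be a semistable abelian variety of dimension $g$. Then, for every finite extension $F_1/F$,
$$\bigl[A(F_1)[p^\infty]:A(F)[p^\infty]\bigr]\leq \beta(e_{F_1})^g.$$
\end{thm}

Given a finite $p$-subgroup $T$, Theorem \ref{thm-local} bounds $T$ modulo the points fixed by one inertia group above $p$. We bound those fixed points using a second inertia group above $p$, and the two ramification indices multiply in the degree of $K(T)$. Example \ref{ex-two} shows that both inertia groups are needed.

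\begin{remark}
We do not remove the dependence on $\ell$. Doing so would, already for $L=K$, prove the strong uniform boundedness conjecture for abelian varieties. Also, our bounds are polynomial in $[L:K]$, but not in $d$.
\end{remark}

Section \ref{sec-prior} collects the earlier bounds, and the results on semistable reduction and on finite linear groups that we need. In Section \ref{sec-proofs} we prove Theorem \ref{thm-local}, and then a bound that is valid for all abelian varieties (Theorem \ref{thm-general}), from which Theorems \ref{thm-main} and \ref{thm-primary} are deduced. Section \ref{sec-examples} contains examples.

\section{Prior Results in the Literature}\label{sec-prior}

We begin with three earlier bounds on torsion. They are quoted for comparison, and are not used in the proofs of the theorems of the introduction.

\begin{thm}[Masser, \cite{masser}]\label{thm-masser}
Let $A/K$ be an abelian variety of dimension $g$. There is a constant $C(A/K)$ such that $|A(L)_\tors|\leq C(A/K)\,(D\log 2D)^g$ for every extension $L/K$ of degree $D$.
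\end{thm}

Explicit bounds that are polynomial in the degree and in the Faltings height can be found in \cite{gr}. The best exponent for a fixed $A$ has been determined by Le Fourn, Lombardo, and Zywina \cite{llz}, again with constants that depend on $A$.

\begin{thm}[Clark, Xarles, \cite{cx}]\label{thm-cx}
Let $A$ be an abelian variety of dimension $g$ with potentially good reduction over a finite extension $F$ of $\Q_\ell$. Then $|A(F)_\tors|$ is bounded in terms of $g$, $\ell$, and $[F:\Q_\ell]$.
\end{thm}

Any such bound is exponential in $[F:\Q_\ell]$, because of the points over the residue field.

\begin{thm}[Banwait, Derickx, \cite{bd}, \S 1]\label{thm-bd}
For every $d$ there is a constant $A_d$ with the following property. If $E$ is an elliptic curve without CM over a number field $K$ of degree $d$, and $E$ has a point of order $N$ over an extension of $K$ that is unramified at all primes dividing $N$, then $N\leq A_d$.
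\end{thm}

Next we recall the facts about semistable reduction that we will use.

\begin{thm}[Grothendieck, Raynaud, \cite{sga}, \S\S 3--4; see also \cite{fc}, Ch.~II--III]\label{thm-ss}
Let $A/K$ be an abelian variety of dimension $g$ with $A[12]\subseteq A(K)$. Let $w$ be a place of $K$ above a prime $\ell$, with residue field of size $q_w$. Then:
\begin{enumerate}
\item $A$ is semistable at $w$. If $p\neq \ell$ and $\sigma$ lies in an inertia group at $w$, then $(\sigma-1)^2=0$ on the Tate module $T_p(A)$.
\item There is a Galois-equivariant isomorphism $A(\overline{K}_w)\cong\mathcal G(\overline{K}_w)/\Lambda$. Here $\mathcal G$ is an extension of an abelian scheme $\mathcal B$ by a torus of some dimension $t$ over the ring of integers of $K_w$, and $\Lambda\cong\Z^t$ is unramified.
\item For $p\neq\ell$, the characteristic polynomial $f_w$ of an arithmetic Frobenius element at $w$ on $T_p(A)$ lies in $\Z[x]$, and is independent of $p$. Its roots are the eigenvalues of Frobenius on $\Lambda$, on $\mathcal B$, and on the torus. These have absolute values $1$, $\sqrt{q_w}$, and $q_w$, respectively.
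\end{enumerate}
\end{thm}

The uniformization in part (2) exists for a semistable abelian variety over any complete discretely valued field. It has the following standard consequence.

\begin{cor}\label{cor-filtration}
Let $F$ and $A$ be as in Theorem \ref{thm-local}, and put $X=A(\overline F)[p^\infty]$. There are Galois submodules $X^\mu\subseteq X^0\subseteq X$, and an integer $0\leq f\leq g$, such that:
\begin{enumerate}
\item $X^\mu\cong(\mu_{p^\infty})^f$.
\item $X^0$ and $X^0/X^\mu$ are the torsion points of formal groups over $\OO_F$ of height at most $2g$, and of dimensions $g$ and $g-f$, respectively.
\item $Y=X/X^0$ is isomorphic to $(\Q_p/\Z_p)^f$, with trivial Galois action.
\end{enumerate}
\end{cor}
\begin{proof}
Let $X^0$ and $X^\mu$ be the points of the connected part and of the multiplicative part of the $p$-divisible group $\mathcal G[p^\infty]$. Put $f=t+f_{\mathcal B}$, where $f_{\mathcal B}$ is the $p$-rank of the special fiber of $\mathcal B$. The connected part has dimension $g$ and height $2g-f$. The multiplicative part has dimension and height $f$, and it is split because the residue field is algebraically closed. Connected $p$-divisible groups come from formal groups \cite[\S 2.2]{tate}, so only the Galois action on $Y$ remains to be checked.

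Let $x\in\mathcal G(\overline F)$ with $p^nx\in\Lambda$, and let $\sigma\in\Gal(\overline F/F)$. Then $\sigma x-x\in\mathcal G[p^n]$. Its image in $\mathcal B$ reduces to $0$, because $\sigma$ acts trivially on the residue field. Hence $\sigma x-x\in X^0$.
\end{proof}

\begin{remark}\label{rem-unitroots}
In the setting of Theorem \ref{thm-ss}, suppose that $p=\ell$, and let $F$ be the completion of the maximal unramified extension of $K_w$. The rational Tate module $V_p(Y)$ is an extension of $\Lambda\otimes\Q_p$ by $V_p(\mathcal B(\overline{\F}_p))$. The eigenvalues of Frobenius on the latter are the $p$-adic unit roots of the Frobenius polynomial of $\mathcal B$ (see \cite[Ch.~V]{demazure}). Thus, the characteristic polynomial of Frobenius on $V_p(Y)$ divides $f_w$.
\end{remark}

Finally, we need a structure theorem for finite linear groups.

\begin{thm}[Larsen, Pink, \cite{lp}, Theorem 0.2]\label{thm-lp}
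For every $n$ there is a constant $J(n)$ with the following property. For any prime $q$, every subgroup $H$ of $\GL(n,\F_q)$ has normal subgroups $H_3\subseteq H_2\subseteq H_1$ such that $[H:H_1]\leq J(n)$, the quotient $H_1/H_2$ is a product of simple groups of Lie type in characteristic $q$, the quotient $H_2/H_3$ is abelian of order prime to $q$, and $H_3$ is a $q$-group.
\end{thm}

Explicit values of $J(n)$ follow from \cite{collins}. We also recall that a simple group of Lie type in characteristic $q>7$ has order divisible by $q$, and is not isomorphic to a simple group of Lie type in any other characteristic \cite{klst}.

\section{Proofs}\label{sec-proofs}

\subsection{The local bound}
We start by counting torsion points on formal groups. The first part of the following lemma is classical.

\begin{lemma}\label{lem-formal}
Let $F$ be a complete discretely valued field of characteristic $0$ and residue characteristic $p$, with ring of integers $\OO$ and maximal ideal $\mathfrak m=(\pi)$, and let $e=e_F$. Let $\mathcal F$ be a commutative formal group of dimension $r$ over $\OO$. Then:
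\begin{enumerate}
\item If $\mathcal F(\mathfrak m)$ has a point of order $p^n$, then $\varphi(p^n)\leq e$.
\item If $H\subseteq\mathcal F(\mathfrak m)$ is a finite $p$-group, then $|H|\leq(1+e\log_p|H|)^r$.
\item If $\mathcal F$ has height at most $2g$, then $|\mathcal F(\mathfrak m)[p^\infty]|\leq\beta(e)^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Normalize the valuation by $\nu(\pi)=1$, and for a point $x$ let $\nu(x)$ be the least valuation of its coordinates. The map $[p]$ multiplies invariant differentials by $p$, so its partial derivatives are divisible by $p$. Hence all its terms of degree less than $p$ have coefficients divisible by $p$. It follows that $\nu([p]x)=e+\nu(x)$ if $\nu(x)>e/(p-1)$, and that $\nu([p]x)\geq p\,\nu(x)$ otherwise. By the first formula, a non-zero point of $p$-power order has $\nu(x)\leq e/(p-1)$. By the second, if $x$ has order $p^n$ with $n\geq1$, then
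$$p^{n-1}\leq\nu([p^{n-1}]x)\leq e/(p-1).$$
This shows (1).

For (2), let $R$ be the image of $\OO[[x_1,\ldots,x_r]]$ in the ring $\OO^H$ of functions on $H$. The coordinates separate points, so $R$ is a lattice of rank $|H|$ in $F^H$. We identify the dual of $F^H$ with the group algebra $F[H]$, and write $R^\vee\subseteq F[H]$ for the dual lattice. Let $\alpha,\alpha'\in R^\vee$, let $\phi\in\OO[[x_1,\ldots,x_r]]$, and expand $\phi(x+_{\mathcal F}y)=\sum c_{IJ}x^Iy^J$, with $c_{IJ}\in\OO$. Then
$$(\alpha\alpha')(\phi)=\sum c_{IJ}\,\alpha(x^I)\,\alpha'(x^J)\in\OO.$$
Thus $R^\vee$ is a subring of $F[H]$ that is finite over $\OO$. In particular, $\chi(\alpha)$ is integral over $\OO$ for every $\alpha=\sum\alpha_h[h]\in R^\vee$ and every character $\chi:H\to\overline F^\times$. Therefore
$$|H|\,\alpha_h=\sum_\chi\chi(\alpha)\chi(h)^{-1}\in\OO$$
for all $h\in H$. By duality, $\pi^s\OO^H\subseteq R$, where $s=\nu(|H|)=e\log_p|H|$.

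Now, a power series with no terms of degree $\leq s$ takes values in $\pi^{s+1}\OO$ on $H$, so its image lies in $\pi R$. Hence the vector space $R/\pi R$, of dimension $|H|$, is spanned by the monomials of degree $\leq s$. There are at most $(1+s)^r$ of these, which proves (2).

Finally, by (1), the group $\mathcal F(\mathfrak m)[p^\infty]$ is killed by $p^n$ for some $n\leq1+\log_2e$. Its order is then at most $p^{2gn}$, and (3) follows from (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
We use the notation of Corollary \ref{cor-filtration}. For a finite extension $F'/F$, we write $X(F')$ for the points of $X$ defined over $F'$ (and similarly for $X^0$), and $Y_{F'}$ for the image of $X(F')$ in $Y$. By Lemma \ref{lem-formal}, the group $X^0(F')$ is finite. We have
\begin{equation}\label{eq-index}
[X(F_1):X(F)]=\frac{|X^0(F_1)|}{|X^0(F)|}\cdot[Y_{F_1}:Y_F].
\end{equation}
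Let $p^a$ be the number of $p$-power roots of unity in $F_1$. Put $F_0=F(\mu_{p^a})$ and $k=[F_1:F_0]$. Since $e_{F_0}\geq\varphi(p^a)\geq p^a/2$, we have $kp^a\leq 2e_{F_1}$. Lemma \ref{lem-formal}, applied to $X^0/X^\mu$, gives
$$|X^0(F_1)|\leq p^{af}\,\beta(e_{F_1})^{g-f}.$$

Galois acts trivially on $Y$, so the trace from $F_1$ to $F_0$ shows that $kY_{F_1}\subseteq Y_{F_0}$. The group $Y/Y_{F_0}$ is divisible of corank at most $f$, and therefore
$$[Y_{F_1}:Y_{F_0}]\leq k^f.$$

The extension $F_0/F$ is cyclic, because $\sqrt{-1}\in F$. Let $\gamma$ be a generator of its Galois group. The map $Q\mapsto\gamma Q-Q$ induces a homomorphism
$$Y_{F_0}\longrightarrow X^0(F_0)/(\gamma-1)X^0(F_0)$$
with kernel $Y_F$. An endomorphism of a finite abelian group has kernel and cokernel of the same order, so $[Y_{F_0}:Y_F]\leq|X^0(F)|$. Substituting these three bounds in \eqref{eq-index}, we obtain
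$$[X(F_1):X(F)]\leq(kp^a)^f\,\beta(e_{F_1})^{g-f}\leq\beta(e_{F_1})^g. \qedhere$$
\end{proof}

\subsection{Unramified torsion}
Put $p_0=\max\{7,\,2g+1,\,J(2g)\}$ and $m=2\prod_{p\leq p_0}p$. Until the end of the proof of Theorem \ref{thm-general}, we assume that $[K:\Q]\leq d$ and that
\begin{equation}\label{eq-prepared}
\sqrt{-1}\in K\quad\text{and}\quad A[m]\subseteq A(K).
\end{equation}
This can be achieved by an extension of degree at most $2|\GL(2g,\Z/m\Z)|$. Since $12$ divides $m$, the variety $A$ is then semistable everywhere.

Let $G_K=\Gal(\overline K/K)$, let $\rho_p:G_K\to\GL(2g,\Z_p)$ be the representation on $T_p(A)$, and let $G_p$ be its image. For a place $v$ of $\overline K$ above $p$, let $I_v\subseteq G_K$ be the inertia group, and let $F_v$ be the completion of its fixed field. Then $I_v$ is the absolute Galois group of $F_v$, we have $e_{F_v}\leq d$, and Theorem \ref{thm-local} applies to $A/F_v$.

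Let $\Gamma_p$ be the closed subgroup of $G_K$ generated by all the $I_v$ with $v\mid p$. It is a normal subgroup. Let $p^{b_p}$ be the exponent of the group of points of $A[p^\infty]$ that are fixed by $\Gamma_p$, and define
$$B(A/K)=\prod_p p^{b_p}.$$

The next result shows that this quantity is finite, and it is the only step that uses a place of good reduction. Applying class field theory to determinants of subquotients is a well-known technique (see for instance \cite{lv}). As in \cite{bd}, we evaluate the resulting character at a rational prime, so that the class number of $K$ does not appear.

\begin{prop}\label{prop-unramified}
Suppose that $A$ has good reduction at a place above $\ell$. Then $B(A/K)\leq\ell^{\,c_0}$, where $c_0$ is effectively computable in terms of $g$ and $d$.
\end{prop}
\begin{proof}
For each place $w\mid\ell$ of $K$, let $e_w$ be its ramification index over $\Q$, let $\phi_w\in G_K$ be a Frobenius element, and let $\alpha_{w,1},\ldots,\alpha_{w,2g}$ be the roots of $f_w$. Define
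$$R=\prod_{r=1}^{2g}\ \prod_{(S_w)}\Bigl(\,\prod_{w\mid\ell}\prod_{i\in S_w}\alpha_{w,i}^{e_w}-1\Bigr),$$
where $(S_w)_{w\mid\ell}$ runs over the tuples of subsets of $\{1,\ldots,2g\}$ that all have size $r$. By symmetry, $R\in\Z$. We have $|\alpha_{w,i}|\geq1$ for all $w$ and $i$, with strict inequality at the place of good reduction, so $R\neq0$. There are at most $2^{2gd}$ factors, each of absolute value at most $2\ell^{2gd}$.

Let $k=0$ if $p\neq\ell$. If $p=\ell$, let $k$ be the largest integer with $\varphi(\ell^k)\leq d$, so that $\ell^k\leq 2d$. It suffices to prove that, for every $p$,
\begin{equation}\label{eq-bp}
b_p\leq k+2g(2g+1)\operatorname{ord}_p(R).
\end{equation}

Let $P$ be a point of order $p^n$ fixed by $\Gamma_p$, with $n>k$, and let $M$ be the $G_K$-module generated by $P$. Then $\Gamma_p$ acts trivially on $M$. Put $M'=M/M[p^k]$. For $0\leq i<n-k$, the dimensions of $p^iM'/p^{i+1}M'$ form a non-increasing sequence of integers between $1$ and $2g$. Thus some value $r$ is taken at $s\geq(n-k)/2g$ consecutive indices $i,\ldots,i+s-1$, and $M''=p^iM'/p^{i+s}M'$ is free of rank $r$ over $\Z/p^s\Z$. Let $\psi:G_K\to(\Z/p^s\Z)^\times$ be the character given by the action on $\bigwedge^rM''$.

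The character $\psi$ is unramified above $p$. If $\sigma$ belongs to an inertia group at any other finite place, then $(\sigma-1)^2=0$ on $M''$. Hence $(\sigma-1)^{r+1}=0$ on the $r$-th tensor power of $M''$, and so $(\psi(\sigma)-1)^{2g+1}=0$. Therefore, if $u=\lceil s/(2g+1)\rceil$, then $\psi\bmod p^u$ is unramified everywhere (recall that $K$ has no real places). The ideal $\ell\OO_K$ is principal, so Artin reciprocity gives
\begin{equation}\label{eq-artin}
\prod_{w\mid\ell}\psi(\phi_w)^{e_w}\equiv1\bmod p^u.
\end{equation}

If $p\neq\ell$, put $V_w=V_p(A)$. If $p=\ell$, put $V_w=V_p(Y)$, as in Remark \ref{rem-unitroots}. In the second case, the kernel of $M\to Y$ consists of points of $X^0$ fixed by inertia. By Lemma \ref{lem-formal}(1) it is contained in $M[p^k]$, so $M'$ is a quotient of the image of $M$ in $Y$. Hence, in both cases, $M''$ is a $\phi_w$-equivariant quotient of a $\phi_w$-stable lattice $\Lambda_w\subseteq V_w$. By \eqref{eq-artin}, the operator
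$$\Phi=\bigotimes_{w\mid\ell}\Bigl({\textstyle\bigwedge^r}\phi_w\Bigr)^{e_w}\quad\text{on}\quad\bigotimes_{w\mid\ell}{\textstyle\bigwedge^r}\Lambda_w$$
acts trivially on a quotient isomorphic to $\Z/p^u\Z$. Thus $p^u$ divides $\det(\Phi-1)$.

The characteristic polynomial of $\phi_w$ on $V_w$ divides $f_w$. So $\det(\Phi-1)$ is the product of some of the factors of $R$, and the remaining factors are algebraic integers. We conclude that $u\leq\operatorname{ord}_p(R)$, and \eqref{eq-bp} follows, since $n-k\leq2gs\leq2g(2g+1)u$.
\end{proof}

\subsection{Subgroups of $p$-power order}
We first treat a single point.

\begin{lemma}\label{lem-point}
Let $P\in A(\overline K)$ be a point of order $p^n$. There is a place $v$ of $\overline K$ above $p$ such that $\varphi(p^n)\leq p^{b_p}\,e_{F_v(P)}$.
\end{lemma}
\begin{proof}
We claim that, if $\sigma$ lies in a pro-$p$ subgroup of $G_p$ and $a\geq0$, then
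\begin{equation}\label{eq-power}
\sigma^{p^a}-1=\eta\cdot p^a(\sigma-1)\quad\text{for some }\eta\in\GL(2g,\Z_p).
\end{equation}
By induction we may assume that $a=1$. Write $\sigma=1+Z$, so that
$$\sigma^p-1=\Bigl(p+\tbinom p2Z+\cdots+pZ^{p-2}+Z^{p-1}\Bigr)Z.$$
The matrix $Z$ is nilpotent modulo $p$. Thus it suffices to see that $Z^{p-1}/p$ is integral and nilpotent modulo $p$. If $p\leq p_0$, this holds because $Z\equiv0\bmod 2p$, by \eqref{eq-prepared}. If $p>p_0$, it holds because $Z^{2g}\equiv0\bmod p$ and $p-1>2g$. This proves the claim.

The lemma is trivial if $n\leq b_p$, so suppose that $n'=n-b_p\geq1$. The point $p^{n'-1}P$ has order $p^{b_p+1}$, so it is moved by an element $\tau$ of some $I_v$ with $v\mid p$. Put $F=F_v$. Let $W\subseteq I_v$ be the wild inertia group, and let $p^a$ be the size of the orbit $WP$. We shall show that $e_{F(P)}\geq\varphi(p^{n'})$. This is clear if $a\geq n'$, so assume that $a<n'$.

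For $\sigma\in W$, the orbit of $P$ under $\sigma$ has $p$-power size at most $p^a$, so $\sigma^{p^a}P=P$. By \eqref{eq-power}, the point $Q=p^aP$ is fixed by $W$. It follows that $[F(P):F(Q)]\geq p^a$. It also follows that $F(Q)/F$ is Galois, since $I_v/W$ is abelian. Hence $\tau Q-Q$ is a point of $X^0$ defined over $F(Q)$, and its order is at least $p^{n'-a}$ by the choice of $\tau$. Lemma \ref{lem-formal}(1) gives $e_{F(Q)}\geq\varphi(p^{n'-a})$, and so $e_{F(P)}\geq\varphi(p^{n'})$.
\end{proof}

For a finite $p$-subgroup $T\subseteq A(\overline K)$, let $D_p(T)$ be the index in $\Gamma_p$ of the subgroup that fixes every point of $T$. Clearly $D_p(T)\leq[K(T):K]$.

\begin{prop}\label{prop-primary}
There is an effectively computable $C_1=C_1(g,d)$ such that, for every prime $p$ and every finite $p$-subgroup $T\subseteq A(\overline K)$,
$$|T|\leq\bigl(C_1\,p^{b_p}\,D_p(T)\log(2D_p(T))\bigr)^g.$$
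\end{prop}
\begin{proof}
Choose any place $v\mid p$. Let $e=[F_v(T):F_v]$, and let $S\subseteq T$ be the subgroup of points fixed by $I_v$. Theorem \ref{thm-local} gives
$$[T:S]\leq\beta(de)^g.$$
Let $P\in S$ be a point of maximal order $p^n$. The image of $S$ in $Y$ has at most $p^{ng}$ elements, and $|S\cap X^0|\leq\beta(d)^g$ by Lemma \ref{lem-formal}(3). Hence
$$|S|\leq(\beta(d)\,p^n)^g.$$
By Lemma \ref{lem-point}, there is a place $v'\mid p$ such that $e'=[F_{v'}(P):F_{v'}]$ satisfies $p^n\leq2d\,p^{b_p}e'$.

The stabilizer of $P$ in $\Gamma_p$ has index at least $e'$, because $I_{v'}\subseteq\Gamma_p$. This stabilizer contains $I_v$, so the subgroup that fixes all of $T$ has index at least $e$ in it. Therefore $ee'\leq D_p(T)$. On the other hand, the three bounds above give
$$|T|\leq\bigl(2d\,\beta(d)\,p^{b_p}\,e'\beta(de)\bigr)^g.$$
Since $\beta(de)\ll_{g,d}e\log 2e$, the result follows.
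\end{proof}

\subsection{Combining the primes}
We now show that the numbers $D_p$ multiply. If $A$ has good reduction everywhere this is immediate, because $\Gamma_p$ then acts trivially on the torsion of order prime to $p$. In general we compare composition factors, in the manner of Serre \cite{serre}.

\begin{lemma}\label{lem-group}
Let $q$ be a prime, and let $U$ be a closed subgroup of $G_q$ that is topologically generated by pro-$q$ subgroups. Let $\overline U$ be a finite continuous quotient of $U$ that is also a continuous quotient of a closed subgroup of $\prod_{q'\neq q}G_{q'}$. Then $\overline U$ is a $q$-group.
\end{lemma}
\begin{proof}
If $q\leq p_0$, then $G_q$ is a pro-$q$ group by \eqref{eq-prepared}. Suppose that $q>p_0$. A non-abelian composition factor of $\overline U$ is a subquotient of some $G_{q'}$ with $q'\neq q$, and hence of $\GL(2g,\F_{q'})$. By Theorem \ref{thm-lp}, it has order at most $J(2g)$, or it is of Lie type in characteristic $q'$. In neither case is it of Lie type in characteristic $q$.

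Apply Theorem \ref{thm-lp} to the image of $U$ modulo $q$. Let $U_3\subseteq U_2\subseteq U_1$ be the inverse images in $U$ of the resulting subgroups, so that $U_3$ is pro-$q$. The group $U$ has no non-trivial quotient of order prime to $q$, so $U_1=U$. By the previous paragraph, $U_2$ surjects onto $\overline U$. Thus the quotient of $\overline U$ by the image of $U_3$ has order prime to $q$, and it must be trivial.
\end{proof}

\begin{prop}\label{prop-product}
Let $T\subseteq A(\overline K)$ be a finite subgroup, with $p$-primary components $T_p$. Then $[K(T):K]\geq\prod_pD_p(T_p)$.
\end{prop}
\begin{proof}
Let $K_p=K(A[p^\infty])$, and let $K_p'$ be the compositum of the fields $K_q$ with $q\neq p$. Put
$$N_p=\rho_p(\Gal(\overline K/K_p'))\quad\text{and}\quad Q_p=G_p/N_p=\Gal(K_p\cap K_p'/K).$$
Let $\Gamma_p'$ be the closed subgroup generated by all the $\Gamma_q$ with $q\neq p$. Let $\Delta_p$ and $\Delta_p'$ be the images in $Q_p$ of $\Gamma_p$ and $\Gamma_p'$, respectively. Both are normal subgroups.

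By Theorem \ref{thm-ss}(1), the group $\rho_q(I_v)$ is pro-$q$ whenever $v\nmid q$. Hence Lemma \ref{lem-group}, applied to $\rho_p(\Gamma_p')$, shows that $\Delta_p'$ is a pro-$p$ group.

Next, a closed subgroup of a product of pro-$q$ groups, for distinct primes $q$, is the product of its projections. So, for $v\mid p$, the image of $I_v$ in $\Gal(K_p'/K)$ is $\prod_{q\neq p}\rho_q(I_v)$. Consequently, the image of $\Gamma_p$ is $\prod_{q\neq p}\rho_q(\Gamma_p)$. By Lemma \ref{lem-group}, the factor indexed by $q$ has pro-$q$ image in $Q_p$. Thus $\Delta_p$ has order prime to $p$, and in particular it commutes with $\Delta_p'$.

Let $x_p$ be the tuple of all the points of $T_p$, in some fixed order, and let $x=(x_p)_p$, so that $[K(T):K]=|G_Kx|$. The group $Q_p$ acts on the finite set of $N_p$-orbits in $G_Kx_p$. Let $\omega_p$ be the orbit $N_px_p$, and let $\Omega_p$ be the quotient of this set by $\Delta_p'$. We claim that $\Delta_p\omega_p$ injects into $\Omega_p$. Indeed, let $\delta\in\Delta_p$ and $\delta'\in\Delta_p'$. They act as commuting permutations of coprime orders, so the permutation $\delta$ is a power of $\delta'\delta$. Hence, if $\delta'\delta$ fixes a point, then so does $\delta$, which proves the claim.

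For $q\neq p$, the group $\Gamma_p$ acts trivially on $\Omega_q$. Therefore the orbit of the image of $x$ in $\prod_p\Omega_p$ has at least $\prod_p|\Delta_p\omega_p|$ elements. Moreover, the image of $G_K$ in $\prod_pG_p$ contains $\prod_pN_p$, which acts trivially on $\prod_p\Omega_p$. We conclude that
$$|G_Kx|\geq\prod_p|\Delta_p\omega_p|\cdot|N_px_p|\geq\prod_p|\Gamma_px_p|=\prod_pD_p(T_p). \qedhere$$
\end{proof}

\begin{thm}\label{thm-general}
For every $\varepsilon>0$ there is an effectively computable $C_2=C_2(g,d,\varepsilon)$ such that, if $[K:\Q]\leq d$ and $A/K$ satisfies \eqref{eq-prepared}, then
$$|A(L)_\tors|\leq C_2\,\bigl(B(A/K)\cdot[L:K]\bigr)^{g+\varepsilon}$$
for every finite extension $L/K$.
\end{thm}
\begin{proof}
Let $T=A(L)_\tors$, let $N=|T|$, and let $\omega(N)$ be the number of prime divisors of $N$. Choose $0<\delta<1$ such that $g(1+\delta)/(1-\delta)\leq g+\varepsilon$. By Proposition \ref{prop-primary}, there is a constant $C_3=C_3(g,d,\delta)\geq1$ such that $|T_p|\leq C_3\,(p^{b_p}D_p(T_p))^{g(1+\delta)}$ for every $p$. We multiply over the primes dividing $N$, and use Proposition \ref{prop-product}, to obtain
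$$N\leq C_3^{\omega(N)}\bigl(B(A/K)\cdot[L:K]\bigr)^{g(1+\delta)}.$$
Every prime $p\geq C_3^{1/\delta}$ satisfies $C_3\leq p^\delta$. Hence $C_3^{\omega(N)}\leq C_4N^\delta$, where $C_4$ depends only on $C_3$ and $\delta$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-main} and \ref{thm-primary}]
Let $K'=K(\sqrt{-1},A[m])$. The degree $[K':K]$ is bounded in terms of $g$, and $A/K'$ satisfies \eqref{eq-prepared}. Since $A/K'$ is semistable, it has good reduction at a place above $\ell$. By Proposition \ref{prop-unramified}, we have $B(A/K')\leq\ell^{\,c_1}$ for some $c_1=c_1(g,d)$. Note that any constant depending only on $g$ and $d$ can be absorbed into $\ell^{\,c}$, because $\ell\geq2$.

Given $L/K$, we have $A(L)\subseteq A(LK')$ and $[LK':K']\leq[L:K]$. Thus Theorem \ref{thm-main} follows from Theorem \ref{thm-general}, where we may assume that $\varepsilon\leq1$. In the same way, Theorem \ref{thm-primary}(1) follows from Proposition \ref{prop-primary}.

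Finally, Lemma \ref{lem-point} provides a place of $K'(P)$ above $p$ with ramification index at least $\varphi(p^n)/\ell^{\,c_1}$. Restricting it to $K(P)$ divides this index by at most $[K':K]$. This proves Theorem \ref{thm-primary}(2).
\end{proof}

\begin{remark}
By Theorem \ref{thm-general}, Masser's exponent is uniform in any family on which $B(A/K')$ is bounded. For instance, when $g=1$ the dependence on $\ell$ can be removed: Theorem \ref{thm-bd} bounds $B(A/K')$ for curves without CM, and CM curves have potentially good reduction everywhere.
\end{remark}

\section{Examples}\label{sec-examples}

In the first two examples, $K=\Q(\sqrt{-1})$ and $A=E^g$, where $E$ is the curve $y^2=x^3-x$. This curve has CM by $\Z[i]$, and good reduction away from $2$.

\begin{example}\label{ex-sharp}
Let $N$ be the product of the first $k$ primes congruent to $1$ modulo $4$, and let $L=K(E[N])$. Then $|A(L)_\tors|\geq N^{2g}$, while
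$$[L:K]\leq|(\Z[i]/N)^\times|=\varphi(N)^2.$$
Since $N/\varphi(N)\to\infty$ as $k\to\infty$, the ratio $|A(L)_\tors|/[L:K]^g$ is unbounded. Thus, for every $g$, Theorem \ref{thm-main} is false with $\varepsilon=0$.
\end{example}

\begin{example}\label{ex-two}
Let $p\equiv1\bmod4$, write $p=\pi\overline\pi$ in $\Z[i]$, and let $T=A[p^n]$. An inertia group above $\pi$ fixes $A[\overline\pi^n]$, and acts on $A[\pi^n]$ through the full group $(\Z/p^n\Z)^\times$. Above $\overline\pi$ the roles are exchanged. In the notation of the proof of Proposition \ref{prop-primary}, we have
$$[T:S]=|S|=p^{gn},\qquad e=e'=\varphi(p^n),\qquad D_p(T)=ee'.$$
Hence the exponent in Theorem \ref{thm-local} is optimal. Moreover, all the ramification indices of $K(T)$ above $p$ are smaller than $|T|^{1/2g}$, so a single inertia group can only lead to the exponent $2g$.
\end{example}

\begin{example}
Let $h\in\Z[x]$ be a monic polynomial of degree $2g+1$ that is separable modulo $3$, and let $A_h/\Q$ be the Jacobian of $y^2=h(x)$. These abelian varieties have unbounded height and conductor, but all of them have good reduction at $3$. By Theorem \ref{thm-main}, there is a constant $C(g,\varepsilon)$ such that
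$$|A_h(L)_\tors|\leq C(g,\varepsilon)\,[L:\Q]^{g+\varepsilon}$$
for all such $h$ and all number fields $L$. Equivalently, every finite subgroup $T\subseteq A_h(\overline\Q)$ satisfies $[\Q(T):\Q]\gg_{g,\varepsilon}|T|^{1/(g+\varepsilon)}$.
\end{example}

\end{document}
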